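# Coalescing Markov processes: Kemeny's constant, coming down from infinity, and the mean-field law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mean coalescence time of any finite irreducible continuous-time Markov chain is at most a universal constant times Kemeny's constant of its symmetrization. The same bound holds on general state spaces, where it implies coming down from infinity. For homogeneous motions we determine the particle density at all times up to universal constants. In particular, coalescing Lévy processes on the circle come down from infinity exactly when two particles can meet. We also prove the Bramson–Griffeath asymptotics on unimodular random networks, including supercritical percolation clusters in dimension at least three.

## 1. Introduction

Let $X$ be a Hunt process with infinite lifetime on a Polish space $E$, with a σ-finite invariant measure $m$. Start particles everywhere, move them as independent copies of $X$, and merge them when they meet. If $m$ is a probability measure, "everywhere" means from an i.i.d. sequence with law $m$. Section 5 gives the general definition. On a discrete space it means from every state.

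Let $N(t)$ be the number of clusters at time $t$, and let $\tau_r=\inf\{t:N(t)\le r\}$. The system *comes down from infinity* if almost surely $N(t)<\infty$ for all $t>0$. This forces the dual stepping-stone model to have finitely many types at each fixed positive time [8, §6]. On a finite space, $\tau_1$ has the law of the consensus time of the voter model started from distinct opinions.

We write $T$ for the meeting time of two independent copies of $X$, stationary unless starting points are indicated. The letter $C$ denotes universal constants, and $\asymp$ means equality up to constant factors.

### Previous results

**Coming down from infinity.** Donnelly, Evans, Fleischmann, Kurtz and Zhou [8] proved this for Brownian motion on the circle. They suspected that it holds for every Lévy process on the circle that hits points. For Brownian motion they conjectured that $\sqrt t\,N(t)\to2\sqrt\pi$ almost surely as $t\downarrow0$. Evans, Morris and Sen [9] treated stable processes of index above one, the Sierpinski gasket, and compact spaces with power-law collision estimates. They asked for a method that applies more widely on noncompact spaces.

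**Coalescence time.** Oliveira [14] solved a problem of Aldous and Fill [2] by proving $\mathbb E\tau_1\le Ct_{\rm hit}$ for finite reversible chains, where $t_{\rm hit}$ is the *maximal* mean hitting time. A bound in terms of average hitting times and the mixing time was known for two particles [1]. Bounds on $\mathbb E\tau_1$ in terms of meeting and mixing times involve a logarithm of the number of states [12].

**Density.** Bramson and Griffeath [7], using Sawyer's theorem [15], found the asymptotic density for simple random walk on $\mathbb Z^d$. Hermon, Li, Yao and Zhang [11] found its order for transitive chains with symmetric rates. They obtained exact asymptotics on transient unimodular transitive graphs, and on configuration models and Galton–Watson trees with degrees bounded and at least three. They left Poisson and power-law degrees open. Yu [16] treated a class of symmetric heavy-tailed walks on $\mathbb Z$.

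### New results

Let $L$ be the generator on $L^2(m)$, and put $\mathcal E(f)=-\langle f,Lf\rangle$.

**Theorem 1.** *Let $m$ be a probability measure. Suppose there are an orthonormal basis $(e_j)$ of the mean-zero functions in $L^2(m)$ and numbers $\lambda_j>0$ such that*
$$\mathcal E(f)\ge\sum_j\lambda_j\langle f,e_j\rangle^2\quad(f\in D(L)),\qquad K:=\sum_j\frac1{\lambda_j}<\infty .$$
*Then the system comes down from infinity, and $\mathbb E\tau_1\le CK$.*

No reversibility, homogeneity or heat kernel estimate is assumed. For a finite irreducible chain, take the nonzero eigenvalues of $-(L+L^*)/2$. Then $K$ is Kemeny's constant of the symmetrized chain, that is, its *average* hitting time [2].

For reversible chains $K\le t_{\rm hit}$, so Theorem 1 contains Oliveira's theorem. The gain can be large: a biased walk on an $n$-point path has $K\asymp n$ and exponentially large $t_{\rm hit}$. The supercritical Erdős–Rényi upper bounds on coalescence in [13] also follow at once from the estimate of $K$ proved there.

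The bound is optimal, up to $C$, for every finite spectrum. A pure death chain with rates $\lambda_j$, started from every state, has $\mathbb E\tau_1=\sum1/\lambda_j$, and it is a limit of reversible chains. Symmetrization is necessary, since the directed $n$-cycle has hitting times at most $n$ and $\mathbb ET\asymp n^2$.

Call $X$ *homogeneous* if $E$ is the quotient of a unimodular, locally compact, second countable group by a compact subgroup, $m$ is the image of Haar measure, and the semigroup commutes with the group action. Examples are all Lévy processes and all finite transitive chains. Fix $o\in E$. Let $\rho(t)$ be the mean number of clusters per unit volume, and put
$$h(t)=\int\mathbb P_{o,x}(T\le t)\,m(dx).$$

**Theorem 2.** *Let $X$ be homogeneous, with $h$ finite.*

*(a) For all $t>0$, $\ 1/h(t)\le\rho(t)\le C/h(t)$.*

*(b) If $m(E)=1$, then $\mathbb ET\le\mathbb E\tau_1\le C\,\mathbb ET$.*

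*(c) Along any sequence of such processes and times with $h(\lambda t)/h(t)\to\lambda$ for every $\lambda\in(0,1]$, we have $\rho(t)\sim2/h(t)$.*

Next let $(G,o)$ be an infinite, connected, ergodic unimodular random network [3] with symmetric conductances $c(x,y)$. Particles jump from $x$ to $y$ at rate $c(x,y)$. Let $R(x)$ be the effective resistance from $x$ to infinity.

**Theorem 3.** *Suppose $\mathbb E\sum_yc(o,y)<\infty$ and $\mathbb ER(o)^p<\infty$ for some $p>1$. Then*
$$\alpha:=\mathbb E\sum_yc(o,y)\,\mathbb P_{o,y}(T=\infty\mid G)>0,$$
*and, as $t\to\infty$,*
$$t\,\mathbb P(o\text{ is occupied at time }t\mid G)\longrightarrow1/\alpha\quad\text{in }L^1 .$$

This covers the infinite cluster of supercritical percolation on $\mathbb Z^d$, $d\ge3$. It also covers every supercritical unimodular Galton–Watson tree of finite mean degree, conditioned to be infinite. The resistance condition cannot be weakened to all moments of order below one (Section 7).

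Finally, let $X$ be a Lévy process on the circle $\mathbb T$, on $\mathbb R$ or on $\mathbb Z^d$. Let $\psi$ be the real part of its characteristic exponent, and put
$$\Sigma(t)=\int\frac{d\theta}{1+t\psi(\theta)},$$
where $d\theta$ is Plancherel measure on the dual group. On $\mathbb T$ we take $m(\mathbb T)=1$, so the integral is a sum over $\mathbb Z$.

**Theorem 4.** *If $\Sigma(1)=\infty$, then almost surely no two particles meet. Otherwise:*

*(a) $\rho(t)\asymp\Sigma(t)$, with universal constants. If $t\Sigma(t)$ is slowly varying at $0$ or at $\infty$, then $\rho(t)\sim\Sigma(t)$ there.*

*(b) On $\mathbb T$, $\ N(t)/\mathbb EN(t)\to1$ almost surely as $t\downarrow0$.*

*(c) On $\mathbb T$, let $\mathbb F$ be the completion of the set of particles in the metric given by coalescence times. Almost surely $\mathbb F$ is compact and $\operatorname{Cap}_f(\mathbb F)\asymp1/\mathbb Ef(T)$ for every gauge $f$, with random constants independent of $f$.*

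As in [8, §11], a gauge is a continuous nonincreasing function going from $\infty$ to $0$ on $(0,\infty)$. The capacity is the reciprocal of the infimum of the $f$-energies of probability measures.

Theorem 4 settles both questions from [8] quoted above. The suspected criterion is correct when applied to the difference of two copies of $X$. It fails for $X$ itself, as uniform rotation shows. Part (b), with the mean computed in [8], gives the Brownian conjecture.

I do not identify the constant in Theorem 2(a) outside the regime of part (c). The spectral condition of Theorem 1 is proved sufficient, and is not claimed to be necessary in general.

**Methods.** Killing in dyadic stages is an idea of Oliveira [14], and the Poisson levels follow [8]. Combining moments with control of small clusters is the strategy of [7, 11]. The main new tools are Proposition 6, which needs no mixing, and the recursion in Proposition 11, which needs only that the mass of paths met by one particle grows linearly.

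## 2. Coalescing systems

Given starting points $x_1,x_2,\dots$, take independent copies $\omega_i$ of $X$ started there. We call these the *free paths*. Particle 1 never dies, and its *lineage* is $\zeta_1=\omega_1$. Particle $i$ dies when $\omega_i$ first meets a lineage $\zeta_j$ with $j<i$. Its lineage $\zeta_i$ follows $\omega_i$ until then and $\zeta_j$ afterwards.

If two free paths coincide at a stopping time, swapping their futures preserves the joint law, by the strong Markov property. A standard consequence is that the joint law of the lineages does not depend on the numbering [8, §§6, 8], [9, §2]. Thus every subfamily is a coalescing system, and any chosen particle may be numbered first. The set $\xi^A_t$ of points occupied by the particles started from $A$ is a Markov process, and it increases with $A$.

**Lemma 5 (pruning).** *Start finitely many free particles from the points of $A$. Remove some of them at stopping times, each only when it shares its position with a particle that remains. Then $\xi^A$ can be constructed so that $\xi^A_t$ is always contained in the set of positions of the remaining particles.*

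*Proof.* Put a token on each particle. When a particle carrying a token is removed, pass the token to a remaining particle at the same point. When two tokens meet, discard one. There are finitely many transfers, and each amounts to a swap. So the tokens move independently until they meet, and they form a coalescing system. ∎

Let $\mu=\int\mathbb P_x\,m(dx)$ be the stationary path measure. For a path $\omega$ and an interval $I$, define
$$H_I(\omega)=\mu\{\omega':\omega'_r=\omega_r\text{ for some }r\in I\},\qquad H_s=H_{[0,s]}.$$
This is monotone and subadditive in $I$. By stationarity, $H_{[a,a+s]}(\omega)=H_s(\omega_{a+\cdot})$.

## 3. An inequality for every Markov process

In Sections 3 and 4, $m$ is a probability measure and $\omega$ has law $\mu$. Then $\mathbb E(1-H_s)^k$ is the probability that one stationary particle avoids $k$ independent others up to time $s$. Put
$$s(k)=\inf\{s>0:\ 2k\,\mathbb E(1-H_s)^k\le1/8\}.$$

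**Proposition 6.** *For every integer $r\ge1$, $\ \mathbb E\tau_r\le8\sum_{j\ge0}s(2^jr)$.*

*Proof.* Fix $M<\infty$. For finite $A$, let $F(A)$ be the mean of $\tau_r\wedge M$ for the system started from $A$. Then $F$ is increasing, and the Markov property gives
$$F(A)\le s+\mathbb EF(\xi_s^A).\tag{1}$$
Let $x_1,x_2,\dots$ be i.i.d. with law $m$. Let $a_k$ be the smallest median of $F(\{x_1,\dots,x_k\})$. Then $a_r=0$.

Fix $s>s(k)$ and run $3k$ independent stationary particles, of which $k$ are *hunters* and $2k$ are *prey*. Remove each prey when it first meets a hunter. Let $A_s$ be the set of all $3k$ free positions at time $s$. Let $S_s\subset A_s$ be the positions of the remaining particles.

By (1) and Lemma 5, $\mathbb EF(A_0)\le s+\mathbb EF(S_s)$. Since $A_s$ has the same law as $A_0$,
$$\mathbb E[F(A_s)-F(S_s)]\le s,\tag{2}$$
and the integrand is nonnegative.

At time $s$, the prey and the hunters are independent samples from $m$. So with probability at least $1/4$, $F$ is at least $a_{2k}$ on the prey and at most $a_k$ on the hunters. With probability at least $7/8$, all the prey have been removed. When both events occur, the integrand in (2) is at least $a_{2k}-a_k$. Letting $s\downarrow s(k)$ gives
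$$a_{2k}-a_k\le8s(k).$$

As $k\to\infty$, $F(\{x_1,\dots,x_k\})$ increases to a symmetric function of the $x_i$. By the Hewitt–Savage law this limit is constant, and by monotone convergence it equals $\mathbb E[\tau_r\wedge M]$. The medians converge to the same constant. Sum over $k=2^jr$ and let $M\to\infty$. ∎

## 4. Proof of Theorem 1

We need a time-dependent form of the standard $H^{-1}$ estimate of Kipnis–Varadhan type. In this lemma $m$ may be infinite.

**Lemma 7.** *Let $b_r\in L^2(m)$ and $\kappa_r\ge0$ be piecewise constant in $r\in[0,s]$. Suppose $\langle b_r,f\rangle^2\le\kappa_r\mathcal E(f)$ for all $f\in D(L)$. Then*
$$\int\Big(\int_0^sb_r(X_r)\,dr\Big)^2d\mu\le2\int_0^s\kappa_r\,dr.$$

*Proof.* Let $\phi_r=\int_r^se^{(v-r)L}b_v\,dv$. Then $\phi_r\in D(L)$, $\phi_s=0$, and $-\partial_r\phi_r=L\phi_r+b_r$ away from finitely many times. The left side equals $2Q$, where
$$Q=\int_0^s\langle b_r,\phi_r\rangle\,dr=\tfrac12\|\phi_0\|^2+\int_0^s\mathcal E(\phi_r)\,dr.$$
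By the hypothesis and Cauchy–Schwarz, $Q^2\le Q\int_0^s\kappa_r\,dr$. ∎

Under the assumptions of Theorem 1, put $\gamma=K+\sum_je_j^2/\lambda_j$. Then $\int\gamma\,dm=2K$.

**Lemma 8.** *For all $s>0$ and $k\ge1$,*
$$\mathbb E(1-H_s)^k\le\int\Big(1+\frac s{2\gamma}\Big)^{-k}dm.$$

*Proof.* Write $f_B$ for the $m$-average of $f$ over $B$. Expanding in the basis and using Cauchy–Schwarz and Jensen,
$$(f_B-f_E)^2\le\mathcal E(f)\sum_j\frac{((e_j)_B)^2}{\lambda_j}\le\gamma_B\,\mathcal E(f).\tag{3}$$

Choose successively finer countable Borel partitions of $E$, the $n$th having cells of diameter at most $1/n$. Let $\gamma_n$ be the conditional expectation of $\gamma$ given the $n$th partition.

Condition on $\omega$. For $is/n\le r<(i+1)s/n$, let $B_r$ be the cell containing $\omega_{is/n}$. It has positive measure almost surely. Put $\kappa_r=1/\gamma_{B_r}$ and
$$Z_n=\int_0^s\kappa_r\frac{\mathbf 1_{B_r}(X_r)}{m(B_r)}\,dr,\qquad z_n=\int_0^s\kappa_r\,dr=\frac1n\sum_{i=0}^{n-1}\frac s{\gamma_n(\omega_{is/n})}.$$
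Under $\mu$, $Z_n$ has mean $z_n$. By (3) and Lemma 7, applied to the centred integrand, its variance is at most $2z_n$. The second moment inequality gives
$$\mu(Z_n=0)\le(1+z_n/2)^{-1}.$$

Suppose $Z_n>0$ for infinitely many $n$. By compactness of $[0,s]$, there is a time $r$ at which one of $X_r,X_{r-}$ equals one of $\omega_r,\omega_{r-}$. Independent Hunt processes almost surely have no common jump time. So the infimum over $r\le s$ of the distance between $X_r$ and $\omega_r$ is zero. Quasi-left-continuity, applied to the first times that this distance falls below $1/l$ for $l=1,2,\dots$, shows that the paths almost surely meet by time $s$.

Therefore $1-H_s(\omega)\le\liminf_n(1+z_n/2)^{-1}$ almost surely. Fatou's lemma, convexity of $z\mapsto(1+z/2)^{-k}$ and stationarity give
$$\mathbb E(1-H_s)^k\le\liminf_n\int\Big(1+\frac s{2\gamma_n}\Big)^{-k}dm.$$
Finally, $\gamma_n\to\gamma$ almost everywhere by martingale convergence. ∎

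*Proof of Theorem 1.* Let $\gamma^*$ be the decreasing rearrangement of $\gamma$ on $(0,1)$. Put $c_i=2^{-i}\gamma^*(2^{-i})$, so that $\sum_{i\ge1}c_i\le4K$.

Lemma 8 gives $s(1)\le64K$. For $k=2^j\ge2$, the integrand in Lemma 8 is at most $\min\{1,16\gamma^2/(ks)^2\}$. Splitting $(0,1)$ at $1/(32k)$ gives
$$2k\,\mathbb E(1-H_s)^k\le\frac1{16}+\frac{32}{ks^2}\sum_{i=1}^{j+5}2^ic_i^2.$$
Hence
$$s(2^j)\le\sqrt{512}\sum_{i=1}^{j+5}2^{(i-j)/2}c_i,\qquad\text{and so}\qquad\sum_{j\ge0}s(2^j)\le CK.$$
Proposition 6 gives $\mathbb E\tau_1\le CK$. It also gives $\mathbb E\tau_{2^l}\to0$ as $l\to\infty$. Thus $\tau_r\downarrow0$ almost surely, which is coming down from infinity. ∎

## 5. Bounds on the density

From now on we work in the setting of Theorem 2 or Theorem 3, and $\omega$ is a copy of $X$ started at $o$. For networks, $m$ is counting measure and $\mathbb E$ includes the average over $G$. Conditioning on $\omega$ then includes conditioning on $G$. Put $h(s)=\mathbb EH_s(\omega)$, which agrees with the earlier definition.

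Two facts hold in both settings.

*Stationarity.* For closed $I$, the law of $H_I(\omega)$ depends only on the length $|I|$. In particular, $h$ is increasing and subadditive. For networks, the walk does not explode and the network seen from it is stationary [3, Corollaries 4.3 and 4.4].

*Mass transport.* If each point $x$ sends out mass according to an equivariant kernel $k(x,dy)$, then the mean mass received per unit volume is $\mathbb Ek(o,E)$. For networks this is the definition of unimodularity. For homogeneous spaces, the two-sided invariance of Haar measure gives $\int k(x,B)\,m(dx)=k(o,E)m(B)$.

It follows that, for invariant $\phi\ge0$,
$$\mathbb E\int\phi(o,x_2,\dots,x_n)\,m(dx_2)\cdots m(dx_n)$$
is unchanged when the arguments of $\phi$ are permuted. We call this *re-rooting*.

### Cluster masses

Start a particle from each point of a Poisson process on $E\times(0,\infty)$ with intensity $m(dx)\,du$. Call $u$ its *level*. Let $\rho_u(t)$ be the density at time $t$ of the subsystem of levels at most $u$. Then $\rho_u(t)\le u$, and $\rho(t)=\lim_{u\to\infty}\rho_u(t)$.

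Add a particle at $o$ with lineage $\omega$. Let $J_u$ count the Poisson particles of level at most $u$ that have coalesced with it by time $t$. It has mean $uh(t)$, which is finite (for networks, see (10)).

Given $\omega$ and $J_u$, the levels of these particles are independent and uniform on $(0,u)$. This holds for every $u$, so the levels form a mixed Poisson process. Its random rate $V_t$ is the *mass of the cluster*. On a network it is the number of starting vertices in the cluster.

Let each particle of level at most $u$ send to its position at time $t$ the reciprocal of the number of such particles in its cluster. Mecke's formula and mass transport give
$$\rho_u(t)=u\,\mathbb E\frac1{1+J_u}=\mathbb E\frac{1-e^{-uV_t}}{V_t},\qquad\rho(t)=\mathbb E\frac1{V_t},\qquad\mathbb EV_t=h(t).\tag{4}$$
Jensen's inequality gives $\rho(t)\ge1/h(t)$.

### An upper bound

**Proposition 9.** *Suppose that, for some $p>1$ and $\Lambda<\infty$,*
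$$\|1/H_s\|_p\le\frac{\Lambda t}{s\,h(t)}\qquad(0<s\le t).\tag{5}$$
*Then, for $u>0$ and $0<\varepsilon\le1$,*
$$\rho(t)\le\rho_u((1-\varepsilon)t)+C_p\,u^{1-p}\Big(\frac\Lambda{\varepsilon h(t)}\Big)^p.$$

*Proof.* For $j\ge0$, let $I_j=[\varepsilon t/(j+2),\,\varepsilon t/(j+1)]$. Run all particles freely. Remove a particle with level in $(2^ju,2^{j+1}u]$ if, during $I_j$, it meets a particle of level at most $2^ju$. Particles of level at most $2^ju$ cannot be removed before the end of $I_j$. In a simultaneous removal, the lowest particle at that point remains. So this rule satisfies the condition of Lemma 5.

At time $\varepsilon t$ two kinds of particle remain.

- Those of level at most $u$ form a Poisson process of intensity $um$.
- The others have escaped removal. By Mecke's formula and mass transport, their free paths have density $\ell=\sum_{j\ge0}2^ju\,\mathbb E\exp(-2^juH_{I_j})$ at every time.

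Let the first kind coalesce from time $\varepsilon t$ on, and let the second kind move freely. Lemma 5 and the Markov property give
$$\rho(t)\le\rho_u((1-\varepsilon)t)+\ell.$$
To justify the use of Lemma 5, first restrict to levels at most $2^nu$ and to starting points in a set of finite measure. Let that set increase to $E$, using the free density $2^nu$ for dominated convergence. Then let $n\to\infty$.

Finally, $e^{-x}\le C_px^{-p}$ and (5) give
$$\ell\le C_p\,u^{1-p}\Big(\frac\Lambda{\varepsilon h(t)}\Big)^p\sum_{j\ge0}2^{j(1-p)}(j+2)^{2p},$$
and the series converges. ∎

**Lemma 10.** *If $X$ is homogeneous, then $\mathbb EH_s^n\le n!\,h(s)^n$. If also $h(t)>0$, then (5) holds with $p=2$ and a universal $\Lambda$.*

*Proof.* The first claim is Kac's moment argument. Let $T_i$ be the first time that $\omega$ meets the $i$th of $n$ paths integrated against $\mu$. Then $\mathbb EH_s^n$ is at most $n!$ times the measure of $\{T_1\le\dots\le T_n\le s\}$. Integrating out the last path gives at most $H_s(\omega_{T_{n-1}+\cdot})$. By the strong Markov property and homogeneity, this has conditional mean $h(s)$. Iterate.

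The Paley–Zygmund inequality now gives $\mathbb P(H_s\ge h(s)/2)\ge1/8$ for every $s$. Cut $[0,s]$ into $n$ equal intervals. The corresponding variables $H_I(\omega)$ are i.i.d., by the Markov property and homogeneity. Each is at most $H_s$, and each has mean $h(s/n)\ge h(s)/n$. Hence
$$\mathbb P\big(H_s<h(s)/(2n)\big)\le(7/8)^n.$$
So $\|1/H_s\|_2\le C/h(s)$. Subadditivity gives $h(s)\ge s\,h(t)/(2t)$ for $s\le t$. ∎

*Proof of Theorem 2(a) and (b).* The lower bound in (a) follows from (4), and it also settles the case $h(t)=0$. For the upper bound, apply Proposition 9 and Lemma 10 with $\varepsilon=1$ and $u=1/h(t)$.

In (b) the lower bound is immediate, and we may assume $0<\mathbb ET<\infty$. Put $t=2\mathbb ET$, so that $h(t)\ge1/2$. For $s\le t$, Lemma 10 gives
$$\mathbb E(1-H_s)^k\le\mathbb E(kH_s)^{-2}\le C\,t^2/(ks)^2.$$
Thus $s(k)\le Ct/\sqrt k$ once $k$ exceeds a universal constant. For smaller $k$, use $\mathbb E(1-H_s)^k\le\mathbb P(T>s)\le\mathbb ET/s$. Proposition 6 finishes the proof. ∎

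## 6. The mean-field law

**Proposition 11.** *Consider a sequence of systems and times $t$ for which (5) holds with fixed $p$ and $\Lambda$, and*
$$H_{\lambda t}(\omega)/h(t)\to\lambda\quad\text{in }L^1,\qquad0<\lambda\le1.\tag{6}$$
*Then $V_t/h(t)$ converges in law to the distribution with density $4xe^{-2x}$. Moreover, $\mathbb E[h(t)/V_t\mid\omega]\to2$ in $L^1$, and hence $\rho(t)h(t)\to2$.*

*Proof.* Rescale time and $m$ so that $t=1$ and $h(1)=1$. Call a path *good* if $H_1\le2$ on it, and *bad* otherwise. By (6),
$$\eta:=\mathbb E[H_1;\ \omega\text{ bad}]\to0.$$
For an invariant function $f$ of a path, put
$$\mathsf T_If(\omega)=\int\mathbf 1\{\omega'\text{ meets }\omega\text{ during }I\}\,f(\omega')\,\mu(d\omega').$$
Suppose $f$ is uniformly bounded and $f(\omega)$ tends in probability to a constant $w$. Re-rooting and the uniform integrability in (6) give, for closed $I\subset[0,1]$,
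$$\mathbb E|\mathsf T_If-wH_I|\le\mathbb E\big[H_I|f-w|\big]\to0,\qquad\text{so}\qquad\mathsf T_If\to w|I|\ \text{ in }L^1.\tag{7}$$

**Step 1: truncated moments.** Say that $n\ge2$ particles *merge well by time $s$* if they become one cluster at a time $\tau\le s$, and $H_\tau(\zeta_i)\le2$ for every $i$. A single particle always merges well. Put $W_1=1$ and
$$W_n(\omega,s)=\int\mathbb P(\text{the }n\text{ particles merge well by time }s\mid\zeta_1=\omega)\,m(dx_2)\cdots m(dx_n).$$

On this event, each free path $\omega_i$ with $i\ge2$ meets some $\zeta_j$, $j<i$, at a time $r$ with $H_r(\zeta_j)\le2$. Given the earlier lineages, such paths have $\mu$-measure at most $2(i-1)$. Hence
$$W_n\le b_n:=2^{n-1}(n-1)!.$$

We prove by induction on $n$ that
$$W_n(\omega,s)\to w_n(s):=n!\,(s/2)^{n-1}\quad\text{in probability},\qquad0<s\le1.\tag{8}$$
Since $\sum_{j=1}^{n-1}(n-j)=n(n-1)/2$, the proposed limits satisfy
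$$w_n(s)=\int_0^s\sum_{j=1}^{n-1}\binom{n-1}jw_{n-j}(r)\,w_j(r)\,dr\qquad(n\ge2).\tag{9}$$
Fix $n\ge2$ and a partition $0=s_0<\dots<s_q=s$. Write $I_l=[s_{l-1},s_l]$.

**Step 2: upper bound.** Suppose the particles merge well at a time $\tau\in I_l$. Let $S$ be a cluster just before $\tau$ that does not contain particle 1. If $\tau=0$, take a singleton.

Run the families $S$ and $S^c$ separately, using the same free paths. Up to time $\tau$ their lineages are unchanged. So both families merge well by time $s_l$, and their lowest-numbered particles meet during $I_l$. Summing over $l$ and $S$ gives
$$W_n(\omega,s)\le\sum_{l=1}^q\sum_{j=1}^{n-1}\binom{n-1}jW_{n-j}(\omega,s_l)\;\mathsf T_{I_l}[W_j(\cdot,s_l)](\omega).$$
By induction and (7), the right side converges in probability to an upper Riemann sum for (9).

**Step 3: lower bound.** Let $l\ge2$ and $\emptyset\ne S\subset\{2,\dots,n\}$. Let $D_{l,S}$ be the event that $S$ and $S^c$, run separately, merge well by time $s_{l-1}$, and that their survivors meet during $I_l$.

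Call a configuration in $D_{l,S}$ *exceptional* if, for some $i\in S^c$ and $i'\in S$, one of the following holds in the separate systems:

- the lineages of $i$ and $i'$ meet during $[0,s_{l-1}]$;
- one of these two lineages is bad.

In a nonexceptional configuration, the joint system has exactly the two clusters $S$ and $S^c$ at time $s_{l-1}$, and it merges well at a time in $(s_{l-1},s_l]$. These events are disjoint for different $(l,S)$. Hence
$$W_n(\omega,s)\ge\sum_{l=2}^q\sum_{j=1}^{n-1}\binom{n-1}jW_{n-j}(\omega,s_{l-1})\;\mathsf T_{I_l}[W_j(\cdot,s_{l-1})](\omega)-\mathrm{Err}(\omega),$$
where $\mathrm{Err}(\omega)$ is the measure of the exceptional configurations, summed over $(l,S)$.

To bound its mean, fix $l,S,i,i'$. The event in question depends only on the lineages of two independent systems. We may therefore number $i$ and $i'$ first in their systems, and re-root at $i$. Their lineages are then independent free paths, and on $D_{l,S}$ they meet during $I_l$. Integrating out the other particles contributes a factor at most $b_{|S|}b_{|S^c|}$.

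The mean measure of pairs of paths that meet during both $[0,s_{l-1}]$ and $I_l$ is, by inclusion–exclusion,
$$h(s_{l-1})+h(s_l-s_{l-1})-h(s_l).$$
This tends to zero by (6). The mean measure of pairs that meet and include a bad path is at most $2\eta$. Thus $\mathbb E\,\mathrm{Err}\to0$.

The main term converges to a lower Riemann sum for (9), with its first interval omitted. Refining the partition proves (8).

**Step 4: the cluster mass.** Define $V_s'\le V_s$ by counting only particles whose lineages are good. Their levels again form a mixed Poisson process. Re-rooting gives $\mathbb E(V_s-V_s')\le\eta$.

For good $\omega$, Mecke's formula identifies $\mathbb E[(V_s')^{n-1}\mid\omega]$ with the measure of the configurations in which $n$ particles coalesce by time $s$ and all lineages are good. This is at most $W_n(\omega,s)$. Re-rooting at a bad lineage shows that the difference has mean at most $nb_n\mathbb P(\omega\text{ bad})$, which tends to zero.

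So every conditional moment $\mathbb E[(V_s')^k\mid\omega]$ tends in probability to $(k+1)!(s/2)^k$. These moments determine the law of a Gamma variable $\Gamma_s$ with shape $2$ and scale $s/2$. By the method of moments along almost surely convergent subsequences, the conditional law of $V_s'$ converges weakly in probability to that of $\Gamma_s$. The same then holds for $V_s$.

**Step 5: the density.** We have $\mathbb E[1/\Gamma_s]=2/s$. By (4), $\limsup\rho_u(s)\le2/s$ for each fixed $u$. Proposition 9 gives
$$\limsup\rho(1)\le\frac2{1-\varepsilon}+C_p\,u^{1-p}(\Lambda/\varepsilon)^p.$$
Let $u\to\infty$ and then $\varepsilon\to0$. Thus $U=\mathbb E[1/V_1\mid\omega]$ satisfies $\limsup\mathbb EU\le2$. Step 4 shows that $(2-U)^+\to0$ in probability. Together these give $U\to2$ in $L^1$. ∎

*Proof of Theorem 2(c).* By Lemma 10 it suffices to check (6). Normalize as above. Cut $[0,\lambda]$ into $n$ equal intervals, and let $Y_n\ge H_\lambda$ be the sum of the corresponding i.i.d. variables $H_I$. Along the sequence, for fixed $n$,
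$$\mathbb EY_n\to\lambda,\qquad\mathbb E(Y_n-H_\lambda)\to0,\qquad\operatorname{Var}Y_n\le n\,h(\lambda/n)^2\to\lambda^2/n.$$
Let $n\to\infty$. ∎

## 7. Proof of Theorem 3

**Condition (5).** By Dirichlet's principle, $f(x)^2\le R(x)\mathcal E(f)$ for finitely supported $f$, and hence for $f\in D(L)$. Fix $\omega$. Apply Lemma 7 with $\kappa_r=1/R(\omega_r)$ and $b_r=\kappa_r\mathbf 1_{\{\omega_r\}}$.

The variable $\int_0^sb_r(X_r)\,dr$ has $\mu$-integral $\int_0^s\kappa_r\,dr$, and it vanishes unless $X$ meets $\omega$. Cauchy–Schwarz gives
$$H_s(\omega)\ge\frac12\int_0^s\frac{dr}{R(\omega_r)}.$$
By Jensen's inequality and stationarity, $\|1/H_s\|_p\le2\|R(o)\|_p/s$.

Two walkers at distinct vertices $x,y$ meet at rate $2c(x,y)$. The transition kernel of the pair, killed on meeting, is symmetric. Decompose according to the positions just before the first meeting, reverse this kernel, and apply mass transport. The result is
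$$h(t)=1+2\int_0^t\mathbb E\sum_yc(o,y)\,\mathbb P_{o,y}(T>s\mid G)\,ds.\tag{10}$$
So $h(t)/t\to2\alpha<\infty$, and (5) holds with a fixed $\Lambda$ for all $t\ge1$. The lower bound on $H_s$ also shows that $\alpha>0$.

**Condition (6).** The network seen from $\omega$ is a stationary Markov process. It is ergodic, because the transition probabilities between vertices are positive and the network is ergodic. Kingman's subadditive theorem gives $H_t/t\to2\alpha$ in $L^1$, which implies (6).

**Conclusion.** Let $\pi_t(y)$ be the probability, given $G$, that $y$ is occupied at time $t$. Let $\zeta_x$ and $V_t(x)$ be the lineage and cluster size of the particle from $x$. Then
$$h(t)\pi_t(y)-2=\sum_x\mathbb E\Big[\mathbf 1\{\zeta_x(t)=y\}\Big(\frac{h(t)}{V_t(x)}-2\Big)\Bigm|G\Big],$$
because $\sum_x\mathbb P(\zeta_x(t)=y\mid G)=1$. Condition each term on $\zeta_x$, take absolute values and apply mass transport. Proposition 11 gives
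$$\mathbb E|h(t)\pi_t(o)-2|\le\mathbb E\big|\mathbb E[h(t)/V_t\mid\omega]-2\big|\to0.$$
Since $h(t)\sim2\alpha t$, the theorem follows. ∎

**Examples.** The percolation clusters and Galton–Watson trees of Section 1 are standard ergodic unimodular networks. It remains to check their resistance moments.

For percolation, Barlow [5] bounds the on-diagonal heat kernel by a constant times $t^{-d/2}$ after a random time with stretched exponential tail. Integrating shows that $R(o)$ has all moments when $d\ge3$.

For a Galton–Watson tree, keep the vertices with infinite lines of descent, and split a unit flow equally at each of them. The energy in generation $n$ is the average of $1/(d_0\cdots d_{n-1})$ along a ray sampled from the flow. Here the offspring numbers $d_i\ge1$ are independent. For $i\ge1$ they are identically distributed and not almost surely $1$. By Jensen's inequality this energy has $L^2$ norm at most $(\mathbb Ed_1^{-2})^{(n-1)/2}$, which is summable. So $R(o)\in L^2$.

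To see that moments below one do not suffice, attach a leaf to each vertex of $\mathbb Z^3$. Give the new edges i.i.d. conductances $c\le1$ with $\mathbb P(c<\varepsilon)\sim\varepsilon\log(1/\varepsilon)$. Then $\mathbb ER(o)^p<\infty$ for every $p<1$, but $t\rho(t)\ge\frac t2\mathbb Ee^{-ct}\to\infty$.

## 8. Proof of Theorem 4

We use two classical facts; see [6, Chapter II] and [10].

1. For a symmetric Lévy process with exponent $2\psi$, the hitting time $\sigma$ of $0$ satisfies the following identity, with $1/\infty=0$. Both sides are the $\beta$-capacity of a point.
$$\beta\int\mathbb E_xe^{-\beta\sigma}\,m(dx)=\Big(\int\frac{d\theta}{\beta+2\psi(\theta)}\Big)^{-1}.$$
2. A Lévy process in $\mathbb R^2$ almost surely misses a given point, for Lebesgue almost every starting point.

### The criterion and part (a)

Apply the first fact to the difference of two copies of $X$, with $\beta=2/t$. This gives
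$$\int_0^\infty e^{-v}h(tv/2)\,dv=1/\Sigma(t).\tag{11}$$
If $\Sigma(1)=\infty$, then $h\equiv0$ and no two particles meet. Otherwise, monotonicity and subadditivity place the left side between $e^{-2}h(t)$ and $\frac32h(t)$. Theorem 2(a) gives $\rho\asymp\Sigma$.

If $t\Sigma(t)$ is slowly varying, Karamata's Tauberian theorem applied to (11) gives $h(t)\sim2/\Sigma(t)$. So $h$ is regularly varying of index one, and Theorem 2(c) gives $\rho\sim\Sigma$. ∎

*Remark.* On $\mathbb Z^d$ we have $t\Sigma(t)=\int_0^\infty e^{-s/t}p_s\,ds$, where $p_s$ is the return probability of the symmetrized walk. If $p_s=O(1/s)$, this function is increasing and has bounded increments when $t$ is doubled, so it is slowly varying. Hence $\rho(t)\sim\Sigma(t)$ as $t\to\infty$ for every irreducible walk on $\mathbb Z^d$, $d\ge2$, with no moment or symmetry assumption.

### Part (b)

We first prove
$$\operatorname{Var}N(t)\le\mathbb EN(t).\tag{12}$$
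For chains this follows from Arratia's negative correlation inequality [4]. Here is an argument for the circle.

In a single coalescing system started from a finite set $A\cup B$, put
$$\Phi_t(A,B)=\mathbb E\,\#\{(x,y)\in\xi^A_t\times\xi^B_t:x\ne y\}.$$
For any points $a,b$,
$$\Phi_t(A\cup\{a\},B\cup\{b\})\ge\Phi_t(A\cup\{a\},B)+\Phi_t(A,B\cup\{b\})-\Phi_t(A,B),\tag{13}$$
with equality if $a=b$. Indeed, the difference is the probability that $\zeta_a(t)\notin\xi_t^A$, $\zeta_b(t)\notin\xi_t^B$ and $\zeta_a(t)\ne\zeta_b(t)$.

Now run two *independent* coalescing systems, a red one $A_s$ and a blue one $B_s$. Start each from $k$ uniform points. Almost surely, no two different pairs of free paths meet at the same time. This is because the two differences form a Lévy process on $\mathbb T^2$ with a uniform start, and the second fact applies to its lift to $\mathbb R^2$.

Put $M_s=\Phi_{t-s}(A_s,B_s)$ and $\sigma_0=0$. If a red and a blue particle coincide at time $\sigma_n$, mark that pair. Let $\sigma_{n+1}$ be the next time that a pair of living particles other than this one meets, or $t$ if that is earlier.

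If no pair is marked, the living particles evolve as a single coalescing system until $\sigma_{n+1}$. The strong Markov property then gives $\mathbb E[M_{\sigma_{n+1}}\mid\mathcal F_{\sigma_n}]=M_{\sigma_n}$.

If a pair $a,b$ is marked, the same argument applies to each of the three terms on the right of (13), because each omits $a$ or $b$. Moreover, (13) is an equality at time $\sigma_n$. So in all cases $\mathbb EM_{\sigma_{n+1}}\ge\mathbb EM_{\sigma_n}$.

The times $\sigma_n$ reach $t$ after finitely many steps. Otherwise two different pairs would each meet at infinitely many of the $\sigma_n$. By quasi-left-continuity both pairs would then meet at $\sup_n\sigma_n$, which we have excluded.

Since $M$ is bounded, it follows that
$$\mathbb E\Phi_t(A_0,B_0)\le\mathbb E|A_t|\;\mathbb E|B_t|\le\rho(t)^2.$$
By (4) and part (a), every cluster of the infinite system has positive mass. So when the starting points are divided between two infinite i.i.d. samples, every cluster contains points of both. Letting $k\to\infty$ gives $\mathbb E[N(t)(N(t)-1)]\le\rho(t)^2$, which is (12).

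Two stationary particles almost surely do not coincide at a fixed time. Hence $h$ is continuous and $h(0+)=0$. By dominated convergence $\rho$ is also continuous on $(0,\infty)$, and $\rho(0+)=\infty$.

For large $n$, choose $t_n$ with $\rho(t_n)=n^2$. By (12), Chebyshev's inequality and Borel–Cantelli, $N(t_n)/n^2\to1$ almost surely. Monotonicity extends this to all $t\downarrow0$. ∎

### Part (c)

The closed balls of radius $t$ in $\mathbb F$ correspond to the $N(t)$ clusters at time $t$. Thus $\mathbb F$ is compact. The cluster masses define a probability measure $\nu$ on it.

Let $Q(t)$ be the sum of the squared masses, so that $\mathbb EQ(t)=h(t)$. Then $\mathbb EQ(t)^2$ is the probability that by time $t$ particle 1 has coalesced with 2, and 3 with 4.

Join two of these four free paths if they meet by time $t$. If the resulting graph is disconnected, the event requires the edges $12$ and $34$, which have probability $h(t)^2$. Otherwise the graph contains one of 16 spanning trees. A given star has probability $\mathbb EH_t^3$. A given path has probability $\mathbb E[H_t\,\mathsf T_{[0,t]}H_t]$, which is at most $\mathbb EH_t^3$ by re-rooting and $2xy\le x^2+y^2$. Lemma 10 therefore gives
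$$\operatorname{Var}Q(t)\le96\,h(t)^3.$$

Arguing as above along times with $h(t_n)=n^{-2}$, we get $Q(t)/h(t)\to1$ almost surely as $t\downarrow0$. Together with part (b) and Theorem 2(a), this gives a finite random $D$ such that
$$Q(t)\le Dh(t)\quad\text{and}\quad N(t)\le D/h(t)\qquad\text{for all }t>0.$$

The $f$-energy of a probability measure $\nu'$ on $\mathbb F$ is
$$\int_0^\infty(\nu'\otimes\nu')\{\text{distance}\le t\}\,(-df(t)).$$
For every $\nu'$, the integrand is at least $1/N(t)$ by Cauchy–Schwarz. For $\nu'=\nu$ it equals $Q(t)$. Since $\int_0^\infty h(t)\,(-df(t))=\mathbb Ef(T)$, the infimum of the energies lies between $D^{-1}\mathbb Ef(T)$ and $D\,\mathbb Ef(T)$. ∎
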